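# Graph Isomorphism for Unit Disk Graphs and Sparse Induced-Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Graph Isomorphism is polynomial-time solvable on unit disk graphs. The algorithm needs no geometric representation and works for the translates of any planar convex body, which extends Neuen's theorem on unit squares. The same algorithm runs in polynomial time on every class that excludes a fixed induced minor and a fixed complete bipartite subgraph, which extends Ponomarenko's theorem on excluded minors. We also prove that the problem is GI-complete on disk graphs and on unit ball graphs in three dimensions. This settles its complexity for ball graphs and for unit ball graphs in every dimension.

## 1 Introduction

Graph Isomorphism asks whether two given graphs differ only in the names of their vertices. No polynomial-time algorithm for it is known. Babai [2] gave a quasi-polynomial algorithm, and a recent preprint [15] lowers the bound to $n^{O(\log n)}$. The problem is *GI-complete* on a class of graphs if the general problem reduces in polynomial time to its restriction to that class.

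A long line of work aims to separate the GI-complete classes from the tractable ones, especially among *hereditary* classes, that is, classes closed under taking induced subgraphs. Continuing [17, 26], Bonamy et al. [6] did this, up to six cases, for classes defined by two forbidden induced subgraphs. One of their main tools is the polynomial-time algorithm of Grohe and Schweitzer [14] for bounded clique-width. For sparse classes the standard tool is the next theorem, due to Ponomarenko for minors and to Grohe and Marx for topological minors.

**Theorem 1 ([11, 25]).** *For every graph $H$, Graph Isomorphism is polynomial-time solvable on graphs that exclude $H$ as a minor or as a topological minor.*

The analogous statement for induced minors fails unless Graph Isomorphism is in P. Belmonte, Otachi and Schweitzer [5] showed that the problem is GI-complete on $H$-induced-minor-free graphs unless $H$ is complete or is an induced subgraph of one of two five-vertex graphs.

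Intersection graphs of planar shapes are natural hereditary classes with an excluded induced minor. The problem is polynomial-time solvable on interval graphs [18] and GI-complete on grid intersection graphs [30]. Unit disk graphs are among the most studied geometric classes. They include all complete graphs and all grids, so neither Theorem 1 nor clique-width applies to them. Their recognition is NP-hard [7], so an algorithm cannot start by computing a representation. Neuen overcame the same obstacles for squares.

**Theorem 2 ([23]).** *Graph Isomorphism is polynomial-time solvable on intersection graphs of axis-parallel unit squares.*

The case of disks was left open in [23] and, as far as we know, has remained open. We address the following question.

> *Can isomorphism of unit disk graphs be decided in polynomial time, and for which other classes with an excluded induced minor is this possible?*

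### Our Results

We give a polynomial-time algorithm for unit disk graphs and, more generally, for intersection graphs of translates of any planar convex body (Theorem 5). We also give one for graphs that exclude a fixed induced minor and a fixed subgraph $K_{s,s}$ (Theorem 4). This covers all proper minor-closed classes and all $K_{s,s}$-subgraph-free string graphs. For large $s$ the latter contain subdivisions of arbitrarily large cliques, so Theorem 1 does not apply to them.

Both results follow from one isomorphism test (Section 3). It repeatedly either splits a colour class along a low-dimensional invariant subspace, or complements the dense pairs of colour classes and recurses on components. The main work is to prove that one of these two steps is always available (Section 4).

In Section 5 we show that the problem becomes GI-complete if we allow disks of different radii or unit balls in $\mathbb R^3$. Section 6 states the resulting classification.

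The test combines several earlier ideas. Eigenspaces of bounded dimension were used in [4, 10], and Neuen [24] recently obtained them from a failure of quasi-randomness in tournaments. Components after complementation were used for rank-width in [12]. Carrying a permutation group through colour refinement appears in [13].

## 2 Preliminaries

Graphs are finite and simple. Two vertex sets or walks *touch* if they share a vertex or are joined by an edge. An *induced minor* is obtained by deleting vertices and contracting edges. The *1-subdivision* of a graph replaces each edge by a path of length two. Every $h$-vertex graph is an induced minor of the 1-subdivision of $K_h$.

A *ball graph* in $\mathbb R^d$ is an intersection graph of closed Euclidean balls, and it is a *unit ball graph* if the balls have equal radii. For $d=2$ we say *disk* instead of ball.

A *translate graph* is an intersection graph of translates of a planar convex body $B$. Use the norm with unit ball $B-B$. The vertices then become points of a normed plane, adjacent exactly when their distance is at most $1$. By shrinking and perturbing slightly, we may assume that the points are distinct and no three are collinear.

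We use three known geometric results.

**Lemma 1 ([29]).** *No intersection graph of planar convex sets has the 1-subdivision of $K_5$ as an induced minor.*

**Lemma 2 ([22]).** *The translates of a planar convex body cannot cut out all sixteen subsets of a set of four points.*

**Lemma 3 (see [16]).** *There is an absolute constant $C$ with the following property. For every finite $U\subseteq\mathbb R^2$ there are at most $C$ functions $U\to\{\pm1\}$ such that the sign function of any open or closed half-plane differs from one of them on at most $|U|/100$ points.*

### 2.1 Permutation Groups

Let $\Gamma_t$ be the class of finite groups whose non-abelian composition factors have order at most $t$. It is closed under subgroups, quotients and extensions.

A *$\Gamma_t$-coset* is a set of bijections $\Omega\to\Omega'$ that is empty or has the form $\theta\Gamma$ with $\Gamma\in\Gamma_t$. It is stored as $\theta$ and generators of $\Gamma$. We use the standard polynomial-time routines for permutation groups [28], together with the following facts.

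**Fact 1 ([3]).** There is $c=c(t)$ such that every primitive group of degree $b$ in $\Gamma_t$ has order at most $b^c$.

**Fact 2 ([19, 20]).** For fixed $t$, a $\Gamma_t$-coset can be intersected with any coset of a permutation group in polynomial time. In particular, we can find all its members that map a given colouring of $\Omega$ to a given colouring of $\Omega'$.

**Fact 3 (Jordan's theorem).** For every $k$ there is $t$ such that all finite subgroups of $\mathrm{GL}_k(\mathbb C)$ belong to $\Gamma_t$.

### 2.2 Coherent Configurations

See [8] for background. A *coherent configuration on a graph $X$* is a partition of $V(X)^2$ into *basis relations* with the following properties:

- the diagonal and the adjacency relation are unions of basis relations;
- the transpose of a basis relation is a basis relation;
- the span of the adjacency matrices of the basis relations is closed under multiplication.

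A *relation* is a union of basis relations. Compositions of relations are relations. The basis relations on the diagonal partition $V(X)$ into *fibres*. Each basis relation lies in $U\times V$ for two fibres $U,V$ and is biregular. The *density* of $Q\subseteq U\times V$ is $|Q|/(|U||V|)$.

The diagonal of a product of basis matrices is constant on each fibre. Hence, in a uniformly random closed walk with a prescribed sequence of basis relations, each vertex is uniform in its fibre. The two-dimensional Weisfeiler–Leman algorithm computes the coarsest configuration on a coloured graph in which the colour classes are unions of fibres.

For a fibre $U$, the basis matrices in $U\times U$ span a semisimple complex algebra $\mathcal A_U$. Its primitive central idempotents are orthogonal projections, and they can be computed exactly in polynomial time [9]. One of them is $J/|U|$, where $J$ is the all-ones matrix. We call any other one *$k$-small* if its rank is at most $k$. A $k$-small idempotent has at least two distinct columns, because it is non-zero and annihilates $J$.

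**Lemma 4.** *Suppose that a configuration has no $k$-small idempotent. Then every fibre has size $1$ or greater than $k$. Moreover, let $Q\subseteq U\times V$ be a relation of density $q$.*

1. *For all $f:U\to[-1,1]$ and $g:V\to[-1,1]$,*
$$\bigl|\mathbb E_{u,v}[Q(u,v)f(u)g(v)]-q\,\mathbb Ef\,\mathbb Eg\bigr|\le k^{-1/4}.$$
2. *Let $F$ be a bipartite graph with $m$ edges, each labelled by $Q$ or by its complement. Map the two sides of $F$ uniformly at random to $U$ and $V$. The probability that every edge is mapped into its label is within $mk^{-1/4}$ of the product of the densities of the labels.*

*Proof.* If $|U|>1$, then $\mathcal A_U$ has a primitive central idempotent other than $J/|U|$. This proves the first assertion.

Let $M=Q-qJ$, and suppose $M\ne0$. Let $\lambda$ be the largest eigenvalue of $MM^{\mathsf T}$ and $\mu$ its multiplicity. The projection $P$ onto its eigenspace lies in $\mathcal A_U$, and $PJ=0$. Choose a primitive central idempotent $e$ with $Pe\ne0$. Then $e\ne J/|U|$.

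Let the simple module belonging to $e$ have dimension $a$ and multiplicity $b$ in $\mathbb C^U$. Then $\mu\ge b$ and $ab=\operatorname{rank}e>k$. A matrix in $\mathcal A_U$ is determined by any one of its columns, so the regular module embeds in $\mathbb C^U$. This gives $b\ge a$, and hence $\mu>\sqrt k$.

Since $\lambda\mu\le\operatorname{tr}MM^{\mathsf T}\le|U||V|$, the operator norm of $M$ is at most $k^{-1/4}\sqrt{|U||V|}$. This proves (1). For (2), use (1) to replace the edges of $F$ by constants, one at a time. ∎

## 3 A General Isomorphism Test

Fix a configuration on a graph $X$. A pair of fibres $U,V$, possibly equal, is *dense* if more than half of the pairs in $U\times V$ are adjacent. The *flip* $X^*$ is obtained by complementing the edges between $U$ and $V$ for every dense pair. The configuration is also a configuration on $X^*$. A vertex that forms a fibre by itself is isolated in $X^*$.

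A hereditary class is *$k$-reducible* if, for each of its graphs $X$ with at least two vertices, every configuration on $X$ has a $k$-small idempotent or a disconnected flip.

**Theorem 3.** *For fixed $k$, Graph Isomorphism is polynomial-time solvable on every $k$-reducible class.*

Throughout this section $t$ is given by Fact 3. We first prove two lemmas. The first is a version of Miller's hypergraph algorithm [21] for objects that are known only through their transporters; compare [27].

**Lemma 5.** *Let $\Theta$ be a $\Gamma_t$-coset of bijections $\Omega\to\Omega'$. Let $x_1,\dots,x_m$ and $y_1,\dots,y_m$ be objects over $\Omega$ and $\Omega'$ on which bijections act. Suppose that all sets $\Theta_{ij}=\{\theta\in\Theta:\theta x_i=y_j\}$ are given. Then the members of $\Theta$ that map the multiset of the $x_i$ to the multiset of the $y_j$ can be computed in polynomial time.*

*Proof.* After composing with a fixed bijection, we may assume that $\Theta$ is a group $\Gamma$. The answer is empty unless every object occurs in a non-empty $\Theta_{ij}$. If they all do, these sets sort the objects into orbits and identify each object with a coset of a stabiliser.

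We treat each orbit and each multiplicity separately and intersect the answers. It therefore suffices to find the elements of $\Gamma$ that map one given subset of $\Gamma/M$ to another, where $M\le\Gamma$.

We solve a more general *task*. It consists of:

- a group $G\le\Gamma$, a normal subgroup $A$ of $G$ and a non-empty $G$-invariant set $W\subseteq\Omega$;
- two sets $\mathcal S,\mathcal S'$ of $m$ orbits of $B$ on $\Gamma/M$, where $B$ is the pointwise stabiliser of $W$ in $A$.

Each of $\mathcal S,\mathcal S'$ lies within one $A$-orbit. The answer is $\{g\in G:g\mathcal S=\mathcal S'\}$. Initially $G=A=\Gamma$ and $W=\Omega$.

For any normal subgroup $D$ of $G$, the elements of $G$ that map $D\gamma M$ to $D\gamma'M$ form the set $D(G\cap\gamma'M\gamma^{-1})$. We can compute it by Fact 2. This solves the task if $m=1$, which includes the case $|W|=1$.

**Claim 1.** *Let $D$ be normal in $G$, with $B\le D$. Group $\mathcal S$ and $\mathcal S'$ by $D$-orbits into parts $\mathcal S_1,\dots,\mathcal S_r$ and $\mathcal S'_1,\dots,\mathcal S'_r$. Suppose that we know the set $K$ of elements of $G$ mapping the first $r$ of these $D$-orbits onto the other $r$, and the sets $K_{ij}$ of elements mapping $\mathcal S_i$ to $\mathcal S'_j$. Then the answer can be computed in polynomial time.*

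Each $g\in K$ induces a permutation $\pi_g$ of $[r]$. Let it act on $[r]\times\Omega$ by $(i,\omega)\mapsto(\pi_g(i),g\omega)$. Now consider all bijections $(i,\omega)\mapsto(\pi(i),g_i\omega)$ with $\pi\in S_r$ and $g_i\in K_{i\pi(i)}$. If there are any, they form a coset of a direct product of wreath products, whose generators are read off from the $K_{ij}$. Its intersection with $K$ is the answer. ◇

**Case 1.** *$G$ is intransitive on $W$.*

Split $W$ into invariant sets $W_1,W_2$, and let $D$ be the pointwise stabiliser of $W_1$ in $A$. Then $K$ is the answer to a task for $(G,A,W_1)$. Each $K_{ij}$ with $|\mathcal S_i|=|\mathcal S'_j|$ is the answer to a task for $(G,D,W_2)$, and the other $K_{ij}$ are empty. Apply Claim 1.

**Case 2.** *$G$ is transitive on $W$.*

Choose a system of $b\ge2$ blocks on which $G$ acts primitively, and let $N$ be the kernel of this action. By Fact 1, it has at most $b^c$ cosets $g_0N$. For each of them we find the elements of $N$ that map $\mathcal S$ to $g_0^{-1}\mathcal S'$, using Claim 1 for the group $N$ and $D=A\cap N$.

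The $K_{ij}$ are answers to tasks for $(N,D,W)$. To find $K$, note that $[N,A]\le D$. So an element of $N$ that fixes one $D$-orbit fixes every $D$-orbit in the same $A$-orbit. Thus $K$ is a union of at most $r$ single-orbit transporters, each of which can be tested on one of its elements.

It remains to bound the recursion. Let $\Phi=\sum|O|^{c+1}$, summed over the orbits $O$ of $G$ on $W$. By induction, there are at most $m^2\Phi$ leaves. In both cases the squared sizes of the tasks for the $K_{ij}$ in one use of Claim 1 sum to at most $m^2$. In Case 1 the quantity $\Phi$ is additive over $W_1,W_2$. In Case 2 we have $b^c\cdot b(|W|/b)^{c+1}=|W|^{c+1}$. The depth is at most $2|\Omega|$. ∎

By Fact 2, Lemma 5 applies whenever the objects are colourings of an explicitly given set on which $\Theta$ acts.

Consider a vertex colouring $c:V(X)\to\Omega$, where some colours may be unused. Take the coarsest configuration on $(X,c)$. The *refinement* of $c$ puts two vertices in the same class if they lie in the same fibre and have equal columns in every $k$-small idempotent of that fibre. As a partition, the refinement depends only on $X$ and the partition given by $c$.

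An isomorphism $\varphi:X\to X'$ *realises* a bijection $\theta:\Omega\to\Omega'$ if $c'\varphi=\theta c$.

**Lemma 6.** *Given coloured graphs $(X,c),(X',c')$ and a $\Gamma_t$-coset $\Theta$ of bijections between their colour sets, we can compute in polynomial time a $\Gamma_t$-coset $\widehat\Theta$ that acts on the old colours and the refined classes, such that:*

1. *every member extends some $\theta\in\Theta$ and sends each refined class of old colour $\omega$ to one of old colour $\theta(\omega)$;*
2. *if $\varphi$ realises $\theta\in\Theta$, then $\theta$, extended by the action of $\varphi$ on the refined classes, lies in $\widehat\Theta$.*

*Proof.* Run the Weisfeiler–Leman algorithm on both graphs. The initial colour of a pair $(u,v)$ records $c(u)$, $c(v)$, equality and adjacency. The coset $\Theta$ acts on such data. Restrict it to the members that match the colours occurring in the two graphs.

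In each round, the new colour of $(u,v)$ consists of its previous colour and, for all previous colours $i,j$, the number of vertices $w$ such that $(u,w)$ has colour $i$ and $(w,v)$ has colour $j$. Use Lemma 5 to retain the members that match the two sets of new colours. These members act on the new colours.

One round after both colourings have stabilised, every remaining member preserves the structure constants. It therefore induces trace-preserving isomorphisms between the algebras of the fibres, and it matches the $k$-small idempotents.

For a $k$-small idempotent $e$, let $P_e$ be its set of distinct columns. Their inner products are entries of $e$, and they span a space of dimension at most $k$. So we can list all inner-product-preserving bijections $P_e\to P_{e'}$ by trying all images of a spanning set. Call these bijections *isometries*.

Retain the members that send each $e$ to an idempotent with an isometric column set. Extend each of them in all possible ways by one isometry for every $e$. The resulting group is an extension of a product of finite subgroups of $\mathrm{GL}_k(\mathbb C)$ by a group in $\Gamma_t$. Hence it lies in $\Gamma_t$.

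A refined class is described by its fibre and one point from each set $P_e$ of that fibre. Apply Lemma 5 once more to match these descriptions, and restrict the action to the old colours and the refined classes. Property 1 holds because each new colour records the previous one. Property 2 holds because the bijections induced by $\varphi$ survive every step. ∎

*Proof of Theorem 3.* Given coloured graphs $(X,c),(X',c')$ from the class and a $\Gamma_t$-coset $\Theta$, we compute all members of $\Theta$ that are realised by isomorphisms. With a single colour, this decides Graph Isomorphism. We may assume that the graphs have the same order. If that order is $1$, the answer is immediate.

**Case 1.** *Refinement changes at least one of the two partitions.*

If it changes only one, the answer is empty. Otherwise, recurse on the refined colourings with the coset $\widehat\Theta$ of Lemma 6, keeping the old colours as unused colours. Restrict the result to the old colours. By Lemma 6, this is the answer.

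**Case 2.** *Refinement changes neither partition.*

Now the colour classes are the fibres, and there is no $k$-small idempotent. Both flips are therefore disconnected. Restrict $\Theta$ to the members that match the dense pairs of colours.

Let $Z_i$ and $Z'_j$ be the components of the two flips. Adjacency between vertices in different components is determined by their colours. So $\theta$ is realised if and only if the components can be matched in such a way that $\theta$ is realised by an isomorphism $X[Z_i]\to X'[Z'_j]$ for each matched pair.

Recurse on all pairs $X[Z_i],X'[Z'_j]$, which belong to the class. Combine the answers by Lemma 5. Here an object is a coloured graph up to colour-preserving isomorphism, and bijections act by renaming colours.

For the running time, let $n$ be the order of the original graphs. The vertex sets and partitions arising from $X$ form a tree that depends only on $X$, and each level has at most $n$ nodes. Along a branch, Case 2 decreases the number of vertices. Case 1 decreases the number of vertices minus the number of classes, a quantity that Case 2 does not increase. Hence the depth is at most $2n$.

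Each call corresponds to a different pair of nodes at the same depth in the two trees, and each level adds at most $n$ colours. Thus there are $O(n^3)$ calls, each taking polynomial time. ∎

## 4 New Polynomial-Time Results

We show that the classes in Theorems 4 and 5 are $k$-reducible for a suitable $k$. A configuration on a graph is *$\varepsilon$-sparse* if independent uniform vertices from any two fibres, possibly equal, touch with probability less than $\varepsilon$.

Our main tool says that in a connected sparse configuration, a constant fraction of the pairs between two fibres can be joined by walks that rarely touch each other. The walks may be arbitrarily long.

**Lemma 7.** *Let $0<\varepsilon<1$, and consider an $\varepsilon$-sparse configuration on a connected graph $Y$. There are fibres $U,V$, a relation $Q\subseteq U\times V$ of density at least $\varepsilon$, and for each $e=(u,v)\in Q$ a randomly chosen walk $W_e$ from $u$ to $v$, such that the following hold for all basis relations $R,R'\subseteq Q$.*

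1. *All walks $W_e$ with $e\in R$ visit the same sequence of fibres.*
2. *For independent uniform $e\in R$ and $e'\in R'$, independently chosen walks $W_e,W_{e'}$ touch with probability at most $16\varepsilon$.*
3. *For uniform $e\in R$, the walk $W_e$ touches an independent uniform vertex of any fibre with probability at most $4\varepsilon$.*

*Proof.* Fix a fibre $U$. Distance in $Y$ is constant on basis relations. List the basis relations starting in $U$ as $R_0,R_1,\dots$ in order of non-decreasing distance, so that $R_0$ is the diagonal. Put
$$B_i(u)=R_0(u)\cup\dots\cup R_i(u).$$

For $j\ge1$, the relation $R_j$ is contained in the composition of an earlier relation with a basis relation consisting of edges. Hence every $y\in R_j(u)$ can be reached from $u$ by a walk whose other vertices lie in $B_{j-1}(u)$ and whose sequence of fibres depends only on $j$. Fix such walks.

Let $i$ be the least index for which one of the following holds, where $u,u',v$ are independent and uniform in their fibres:

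- (a) $B_i(u)$ touches $B_i(u')$ with probability at least $\varepsilon$;
- (b) for some fibre $V$, the set $B_i(u)$ touches $v\in V$ with probability at least $\varepsilon$.

This index exists because the last $B_i(u)$ is all of $V(Y)$. It is positive by sparsity.

Call a random set a *piece* if it is a uniform vertex of a fibre or is $B_{i-1}(u)$ for uniform $u\in U$. By sparsity and the minimality of $i$, two independent pieces touch with probability less than $\varepsilon$.

**Case 1.** *Condition (a) holds.*

Put $V=U$, and let $Q$ consist of the pairs $(u,v)$ such that $B_i(u)$ touches $B_i(v)$. This is a relation. For each basis relation $R\subseteq Q$, fix $j,\ell\le i$ and a basis relation $S$, consisting of edges or of diagonal pairs, such that $R\subseteq R_jSR_\ell^{\mathsf T}$.

Given $(u,v)\in R$, choose uniformly a pair $(y,y')\in S$ with $y\in R_j(u)$ and $y'\in R_\ell(v)$. Walk from $u$ to $y$, then to $y'$, and then to $v$, using the fixed walks. The resulting walk lies in
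$$B_{i-1}(u)\cup\{y\}\cup\{y'\}\cup B_{i-1}(v).$$
The number of choices of $(y,y')$ is constant on $R$. So if $(u,v)$ is uniform in $R$, then each of $u,y,y',v$ is uniform in its fibre. The walk is thus covered by four pieces.

**Case 2.** *Condition (b) holds.*

Let $Q$ consist of the pairs $(u,v)$ such that $B_i(u)$ touches $v$. The same construction, with $y'=v$, gives walks covered by the three pieces $B_{i-1}(u)$, $\{y\}$ and $\{v\}$.

In both cases (1) holds by construction, and (2) and (3) follow from the union bound. ∎

**Lemma 8.** *For every $h\ge2$ there are $\varepsilon>0$ and $k$ with the following property. If a connected graph $Y$ has an $\varepsilon$-sparse configuration with no $k$-small idempotent, then $Y$ has the 1-subdivision of $K_h$ as an induced minor.*

*Proof.* Let $F$ be obtained from $K_h$ by replacing each edge with a path of length six. It is bipartite. Let $m=|E(F)|$ and $\varepsilon=1/(32m^2)$. Take $Q$ from Lemma 7, and let $q\ge\varepsilon$ be its density. Below, $o(1)$ denotes a term tending to zero as $k\to\infty$, uniformly in $Y$.

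Choose uniformly a map of the two sides of $F$ into $U$ and $V$ that sends every edge into $Q$. Such maps exist by Lemma 4. Call two edges of $F$ *far* if they have no common end and no edge joins them.

**Claim 1.** *The joint distribution of the images of two far edges is within total variation distance $o(1)$ of the uniform distribution on $Q\times Q$.*

For $a,a'\in Q$, map the two edges to $a,a'$ and map all other vertices independently and uniformly. Let $w(a,a')$ be the probability that all other edges are sent into $Q$.

Apply Lemma 4 to $F$, and to the simple graph obtained by gluing two copies of $F$ along the two edges. For uniform $(a,a')$ this gives
$$\mathbb Ew=q^{m-2}+o(1),\qquad \mathbb Ew^2=q^{2m-4}+o(1).$$
Hence $w/\mathbb Ew$ tends to $1$ in $L^2$. This function is the density of the joint distribution with respect to the uniform one. ◇

For each edge of $F$, choose independently the walk that Lemma 7 assigns to its image. The probability that the walks of some two far edges touch is at most $\binom m2(16\varepsilon+o(1))<1$. Fix an outcome in which this does not happen.

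For $i\in V(K_h)$, let $A_i$ be the union of the walks for the first two edges of each path leaving $i$. Let $C_{ij}$ be the union of the walks for the middle two edges of the path from $i$ to $j$. All these sets are connected. The set $C_{ij}$ meets $A_i$ and $A_j$, and no other two of the sets touch.

In each $C_{ij}$, take the interior of a shortest path from $A_i$ to $A_j$. Contract these interiors and the sets $A_i$, and delete all other vertices. The result is the 1-subdivision of $K_h$. ∎

**Theorem 4.** *For every graph $H$ and integer $s$, Graph Isomorphism is polynomial-time solvable on graphs that have neither $H$ as an induced minor nor $K_{s,s}$ as a subgraph.*

*Proof.* Take $\varepsilon$ from Lemma 8 for $h=\max\{2,|V(H)|\}$, and let $k$ be sufficiently large. Suppose that a graph $X$ in the class, with at least two vertices, has a configuration with a connected flip and no $k$-small idempotent. No fibre is a singleton, so all fibres have more than $k$ vertices.

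Suppose that the edges between two fibres have density at least $\varepsilon/2$. By Lemma 4, a random map from $K_{s,s}$ is a homomorphism with probability at least $(\varepsilon/2)^{s^2}-s^2k^{-1/4}$. It fails to be injective with probability at most $2s^2/k$. So $X$ contains $K_{s,s}$, a contradiction.

It follows that $X^*=X$ and that the configuration is $\varepsilon$-sparse. By Lemma 8, $X$ has $H$ as an induced minor, again a contradiction. Hence the class is $k$-reducible, and Theorem 3 applies. ∎

For translate graphs we must also handle dense pairs. We will show that two non-touching walks in the flip then keep their relative orientation, however long they are. This rests on the next lemma. Its first three parts are familiar for disks; see [1].

**Lemma 9.** *Let $X$ be a translate graph, represented by points in general position in a normed plane.*

1. *If the segments of two edges $pq,rs$ cross, then $pr$ or $qs$ is an edge.*
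2. *Every induced four-cycle is a convex quadrilateral, with its vertices in cyclic order.*
3. *$X$ has no induced $K_{2,3}$.*
4. *Let $xabx'$ and $xcdx'$ be induced four-cycles such that $\{a,b\}$ does not touch $\{c,d\}$. Then these two pairs lie on opposite sides of the line $xx'$.*
5. *$X$ has no induced prism, that is, two triangles joined by a perfect matching, whose three matching edges have length at most $1/10$.*

*Proof.* For (1), the triangle inequality at the crossing point gives
$$\|p-r\|+\|q-s\|\le\|p-q\|+\|r-s\|\le2.$$

For (2), opposite sides do not cross, by (1). No vertex lies in the convex hull of the other three, since that hull is contained in the unit ball around the opposite vertex. Hence the diagonals cross.

For (3), let $\{x,x'\}$ be the part of size two. By (2), any two of the other three vertices would lie on opposite sides of the line $xx'$, which is impossible.

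For (4), suppose that both pairs lie on the same side. By symmetry, assume that the ray from $x$ through $c$ lies inside the angle $x'xa$. The quadrilateral $xabx'$ is the union of the triangles $xab$ and $xbx'$, which lie in the unit balls around $a$ and $x'$, respectively. So $c$ lies outside it, and the segment $xc$ crosses $ab$ or $bx'$. As $xb$, $ca$ and $cx'$ are non-edges, both possibilities contradict (1).

For (5), the sides of the two triangles do not cross, by (1). Neither triangle contains a vertex of the other, since that vertex would be adjacent to all three corners. Thus a linear functional of norm $1$ separates the triangles.

Matched vertices are within distance $1/10$, so this functional varies by at most $1/10$ on the first triangle. Moving each corner by at most $1/20$ therefore makes the three corners collinear. The non-edges between the triangles force each side to have length in $(0.9,1]$. We obtain three collinear points with pairwise distances in $(0.8,1.1]$, a contradiction. ∎

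**Theorem 5.** *Graph Isomorphism is polynomial-time solvable on translate graphs. In particular, it is polynomial-time solvable on unit disk graphs. Neither a representation nor the convex body needs to be given.*

*Proof.* By a volume argument, there is an absolute constant $c_0$ such that, in any normed plane, a set of diameter at most $4$ can be partitioned into at most $c_0$ sets of diameter at most $1/10$.

Fix $\varepsilon>0$ smaller than $1/20000$, smaller than $1/(9c_0^3)$, and smaller than the constant of Lemma 8 for $h=5$. Let $k$ be a sufficiently large absolute constant. By Theorem 3, it suffices to show that translate graphs are $k$-reducible.

Suppose that a translate graph $X$ with at least two vertices has a configuration with no $k$-small idempotent and a connected flip $X^*$. All fibres then have more than $k$ vertices. Fix a representation of $X$. In the rest of the proof, touching refers to $X^*$.

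**Claim 1.** *For any two fibres, the pairs at distance at most $1$ have density below $\varepsilon/2$ or above $1-\varepsilon/2$. Consequently, the configuration is $\varepsilon$-sparse on $X^*$.*

These pairs form a relation. If its density were in the remaining range, Lemma 4 would give four points of the first fibre, all of whose subsets are cut out by unit balls centred in the second fibre. This contradicts Lemma 2. Sparsity follows because the diagonal of a fibre has density less than $1/k$. ◇

Call a fibre $U$ *dense* if the pair $U,U$ is dense.

**Claim 2.** *Either $X^*=X$, or every fibre is dense and has diameter at most $2$.*

If a fibre belongs to a dense pair, any two of its vertices have a common neighbour in $X$. Its diameter is then at most $2$. Conversely, in a fibre of diameter at most $4$, the pairs at distance at most $1$ have density at least $1/c_0$. Such a fibre is dense by Claim 1.

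Now let $U$ be dense, and let $V$ be joined to $U$ by an edge of $X^*$. Whether or not the pair $U,V$ is dense, every vertex of $V$ has an $X$-neighbour in $U$. So $V$ has diameter at most $4$ and is dense. The claim follows from the connectivity of $X^*$. ◇

If $X^*=X$, then Lemma 8 contradicts Lemma 1. We may therefore assume that every fibre is dense. In particular, two non-touching vertices of the same fibre are adjacent in $X$.

**Claim 3.** *The graph $X^*$ is triangle-free.*

Suppose that it has a triangle. Choose independently and uniformly two ordered triangles with the same three basis relations as this one. Each vertex is uniform in its fibre, so the two triangles touch with probability at most $9\varepsilon$.

Partition each fibre into at most $c_0$ sets of diameter at most $1/10$. With probability at least $c_0^{-3}>9\varepsilon$, corresponding vertices of the two triangles lie in the same sets. Hence there are non-touching triangles $uvw$ and $u'v'w'$ whose corresponding vertices are within distance $1/10$.

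The pairs $uu',vv',ww'$ are edges of $X$. Between any two of these pairs, $X$ induces a perfect matching. For example, it is $\{uv',u'v\}$ if the corresponding pair of fibres is dense, and $\{uv,u'v'\}$ otherwise.

The six vertices thus induce either $K_{3,3}$ or a prism with matching edges $uu',vv',ww'$. Both contradict Lemma 9. ◇

Write $o(p,q,r)\in\{\pm1\}$ for the orientation of three distinct points.

**Claim 4.** *Let $x_0,\dots,x_L$ and $x'_0,\dots,x'_L$, with $L\ge2$, be non-touching walks in $X^*$ that visit the same sequence of fibres. Then the sign*
$$o(x_1,x'_1,x_0)\;o(x_{L-1},x'_{L-1},x_L)$$
*depends only on that sequence.*

Let $U_i$ be the fibre of $x_i$, and put
$$\alpha_i=o(x_i,x'_i,x_{i+1}),\qquad \beta_i=o(x_i,x'_i,x_{i-1}).$$

The vertices with indices $i$ and $i+1$ induce a four-cycle in $X$. Its cyclic order is $x_i,x'_i,x_{i+1},x'_{i+1}$ if the pair $U_i,U_{i+1}$ is dense, and $x_i,x'_i,x'_{i+1},x_{i+1}$ otherwise. By Lemma 9(2), we have $\beta_{i+1}=\alpha_i$ in the first case and $\beta_{i+1}=-\alpha_i$ in the second.

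It remains to compare $\alpha_i$ with $\beta_i$. Write the two four-cycles through $x_ix'_i$ as $x_iabx'_i$ and $x_icdx'_i$, where $a,b\in U_{i-1}$ and $c,d\in U_{i+1}$. No edge of $X^*$ joins $\{a,b\}$ to $\{c,d\}$. For vertices on different walks this holds by assumption, and for vertices on the same walk it follows from Claim 3.

Suppose that the pair $U_{i-1},U_{i+1}$ is dense. We have $a\ne d$, since only $a$ is adjacent to $x_i$ in $X$. So $ad$ is an edge of $X$, and $x_iadx'_i$ is an induced four-cycle. By Lemma 9(2), the vertices $a,b,c,d$ all lie on the same side of the line $x_ix'_i$. Hence $\alpha_i=\beta_i$.

Otherwise $U_{i-1}\ne U_{i+1}$, and $X$ has no edge between $\{a,b\}$ and $\{c,d\}$. Then $\alpha_i=-\beta_i$ by Lemma 9(4). Multiplying these identities proves the claim. ◇

Apply Lemma 7 to $X^*$ to obtain $Q\subseteq U\times V$ and its walks. Let $\mathcal F_U$ and $\mathcal F_V$ be the families of functions that Lemma 3 gives for $U$ and $V$.

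**Claim 5.** *For every basis relation $R\subseteq Q$ there are $f\in\mathcal F_U$ and $g\in\mathcal F_V$ such that*
$$|\mathbb Ef|\le0.82\qquad\text{and}\qquad \mathbb E_{(u,v)\in R}[f(u)g(v)]\ge0.94.$$

Fix two basis relations consisting of edges of $X^*$, one starting in $U$ and one starting in $V$. Choose $(u,v)\in R$ uniformly, and choose uniform neighbours $r$ of $u$ and $s$ of $v$ in these two relations. Extend $W_{(u,v)}$ by $r$ at the start and by $s$ at the end.

Take an independent copy of this experiment, denoted by primes. The two extended walks visit the same sequence of fibres. By Lemma 7 and sparsity, they touch with probability at most
$$16\varepsilon+4\cdot4\varepsilon+4\varepsilon=36\varepsilon<1/400.$$

Put $h_{u,r}(x)=o(u,x,r)$, with value $+1$ when $x$ lies on the line $ur$. This is the sign function of a half-plane. Define $h_{v,s}$ in the same way. By Claim 4, there is a sign $\chi$, depending only on $R$, such that
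$$h_{u,r}(u')=\chi\,h_{v,s}(v')$$
whenever the extended walks do not touch. By Markov's inequality, with probability at least $3/4$ over $(u,v,r,s)$, this identity fails for at most a $1/100$ fraction of the pairs $(u',v')\in R$.

We next show that $h_{u,r}$ is often far from constant on $U$. If the edges $ur$ and $u'r'$ do not touch, their ends induce a four-cycle in $X$. Its convexity gives
$$h_{u,r}(u')=-h_{u',r'}(u).$$

Let $\mu$ be the probability that $h_{u,r}$ is negative on less than a tenth of $U$. If both independent edges have this property, then they touch or one of $h_{u,r}(u')$ and $h_{u',r'}(u)$ is negative. Hence
$$\mu^2\le4\varepsilon+\mu/5,$$
which gives $\mu<1/4$. The same argument applies with the signs reversed. So $|\mathbb E_Uh_{u,r}|\le0.8$ with probability greater than $1/2$.

Choose $(u,v,r,s)$ that satisfies this bound and the conclusion of Markov's inequality. Let $f\in\mathcal F_U$ and $g\in\mathcal F_V$ approximate $h_{u,r}$ and $\chi h_{v,s}$, respectively. Then $|\mathbb Ef|\le0.82$. Since $R$ is biregular, $f$ and $g$ disagree on at most a $3/100$ fraction of its pairs. ◇

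There are at most $C^2$ possible pairs $(f,g)$. One of them therefore serves for all basis relations in a relation $Q'\subseteq Q$ of density at least $\varepsilon/C^2$. Claim 5 and Lemma 4 now give
$$0.94\le\mathbb E_{(u,v)\in Q'}[f(u)g(v)]\le0.82+\frac{C^2}{\varepsilon}\,k^{-1/4}.$$
This is false for sufficiently large $k$, which completes the proof. ∎

## 5 New GI-complete Results

Both reductions start from a graph $Y$ with $n$ vertices and $m$ edges. Adding six dominating vertices preserves both isomorphism and non-isomorphism. We may therefore assume that $Y$ has minimum degree at least $5$ and that $m>2n$. An *incidence* is a pair consisting of an edge and one of its ends.

**Theorem 6.** *Graph Isomorphism is GI-complete on disk graphs, even on those that are split graphs.*

*Proof.* Number the incidences $1,\dots,N$, where $N=2m$. We construct a graph $q(Y)$ as follows.

1. Create a clique $V_0\cup\dots\cup V_N$, where $V_i=\{v^i_w:w\in[N]\}$.
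2. Create an independent set $U_0\cup\dots\cup U_{N+1}$, where $U_0=V(Y)$, $U_{N+1}=E(Y)$ and $U_i=\{u^i_w:w\in[N]\}$ for $1\le i\le N$.
3. For $1\le i\le N$, join $u^i_w$ to $v^{i-1}_w$ and $v^i_w$.
4. Join $v^0_w$ to the vertex of the incidence $w$, and join $v^N_w$ to its edge.
5. Add all edges between $U_i$ and $V_j$ whenever $j\le i-2$.

Up to isomorphism, $q(Y)$ does not depend on the numbering.

Conversely, $q(Y)$ determines $Y$. Degrees in $U_0$ lie between $5$ and $N/2$. Degrees in $U_i$ equal $(i-1)N+2$ for $i\ge1$, and degrees in the clique are larger than all of these. So the sets $U_i$ are determined. The set $V_i$ consists of the neighbours of $U_i$ that are not in an earlier $V_j$. The paths from Step 3 then recover the incidences.

It remains to show that $q(Y)$ is a disk graph. Give the incidences distinct initial positions in $\{1,\dots,N\}$, so that those with the same vertex are consecutive. Give them distinct final positions in $\{N+1,\dots,2N\}$, so that those with the same edge are consecutive. Let $p^i_w$ be the final position of $w$ if $w\le i$, and its initial position otherwise. Thus only incidence $i$ moves between layers $i-1$ and $i$.

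Let $\delta>0$ be sufficiently small, and put
$$\lambda=100N^2,\qquad h_i=(-1)^i\lambda^{-i},\qquad \eta_i=\frac{\delta^2}{4|h_{i-1}|}.$$
Below, *outwards* means away from the horizontal axis.

Represent $v^i_w$ by the disk with a vertical diameter from $(\delta p^i_w,h_i)$ to $(\delta p^i_w,h_{i+1})$, with one modification. For $1\le i\le N$, move the ends at height $h_i$ of the diameters of $v^{i-1}_i$ and $v^i_i$ outwards by $\eta_i$. All these disks contain the origin.

For $1\le i\le N$ and $w\ne i$, represent $u^i_w$ by the point $(\delta p^i_w,h_i)$. The unmodified disks of $V_{i-1}\cup V_i$ meet the line at height $h_i$ in a single point. The two disks modified at that height meet it in chords of half-length less than $\delta$. Hence, among these disks, our point lies exactly in $v^{i-1}_w$ and $v^i_w$.

Represent $u^i_i$ by a disk of radius $\rho_i=32N^2|h_{i-1}|$ centred on the vertical axis. Place it so that its point nearest to the horizontal axis lies $\eta_i/2$ outwards from height $h_i$. Since $\eta_i\rho_i/2=(2N\delta)^2$, it contains both moved ends. It misses all other disks of $V_{i-1}\cup V_i$ and all other members of $U_i$. For $i\ge2$, it stays at absolute heights below $0.7|h_{i-2}|$.

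Suppose that the incidences of $y\in U_0$ have initial positions $a,\dots,b$. Represent $y$ by a point with first coordinate $\delta(a+b)/2$, at the height near $h_0$ where an unmodified disk of $V_0$ has a chord of half-length $\delta(b-a+1)/2$. For small $\delta$, this point lies in exactly the required disks of $V_0$. Represent $U_{N+1}$ in the same way near height $h_{N+1}$.

Every member of $U_i$ contains a point tending to $(0,h_i)$ as $\delta\to0$. It therefore meets all disks of $V_j$ with $j\le i-2$. By comparing heights, it misses all disks of $V_j$ with $j\ge i+1$ and all members of the other sets $U_j$. Finally, replace the points by sufficiently small disks. ∎

**Theorem 7.** *Graph Isomorphism is GI-complete on unit ball graphs in $\mathbb R^3$.*

*Proof.* Create three cliques: one on the vertices of $Y$, one on its edges and one on its incidences. Join each incidence to its vertex and its edge. The degrees in these cliques are at most $2n-2$, exactly $m+1$ and exactly $2m+1$, respectively. As $m>2n$, the resulting graph determines $Y$.

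Number the vertices and the edges. Represent vertex $i$, edge $j$ and incidence $(i,j)$ by
$$a_i=\bigl(2\delta i,\ 0,\ 1-\delta^2(i^2+\tfrac12)\bigr),\qqu c_j=\bigl(0,\ 2\delta j,\ -1+\delta^2(j^2+\tfrac12)\bigr),$$
$$b_{ij}=\bigl(\delta i,\ \delta j,\ \tfrac12\delta^2(j^2-i^2)\bigr).$$
Direct expansion gives
$$\|a_{i'}-b_{ij}\|^2=1+\delta^2\bigl(2(i-i')^2-1\bigr)+O(\delta^4),$$
$$\|c_{j'}-b_{ij}\|^2=1+\delta^2\bigl(2(j-j')^2-1\bigr)+O(\delta^4).$$
For small $\delta$, points of the same kind are close together, and $\|a_i-c_j\|$ is close to $2$. Hence the balls of radius $1/2$ around these points represent the graph. ∎

## 6 Classifying the Complexity of Graph Isomorphism for Ball Graphs

We now collect the results for ball graphs.

**Theorem 8.** *Let $d\ge1$.*

1. *Graph Isomorphism is polynomial-time solvable on unit ball graphs in $\mathbb R^d$ if $d\le2$, and on ball graphs in $\mathbb R^d$ if $d=1$.*
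2. *Graph Isomorphism is GI-complete on unit ball graphs in $\mathbb R^d$ if $d\ge3$, and on ball graphs in $\mathbb R^d$ if $d\ge2$.*

*Proof.* Ball graphs in $\mathbb R^1$ are interval graphs, so the first statement follows from [18] and Theorem 5. The second follows from Theorems 6 and 7, since a representation in one dimension gives a representation in every higher dimension. ∎

The radii in the proof of Theorem 6 span a very large range, which suggests the following question.

**Open Problem 1.** *What is the complexity of Graph Isomorphism on disk graphs in which the ratio of the largest radius to the smallest is bounded by a constant?*

## 7 Conclusions

We determined the complexity of Graph Isomorphism on ball graphs and on unit ball graphs in every dimension, the main case being the polynomial-time algorithm for unit disk graphs. The same algorithm shows that the hardness results of [5] for excluded induced minors depend on large complete bipartite subgraphs, unless Graph Isomorphism is in P.

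We made no attempt to optimise the degree of the polynomials. It is an absolute constant in Theorem 5 and depends on $H$ and $s$ in Theorem 4.

Theorem 4 does not cover all graphs of bounded degree, since every graph is an induced minor of a graph of maximum degree three. It would be interesting to know whether it remains true when $H$ is excluded only as an induced subdivision. That statement would contain both Theorem 1 and Theorem 4.

## References

1. A. Atminas and V. Zamaraev. On forbidden induced subgraphs for unit disk graphs. *Discrete Comput. Geom.* 60, 2018.
2. L. Babai. Graph isomorphism in quasipolynomial time. *STOC*, 2016.
3. L. Babai, P. J. Cameron and P. P. Pálfy. On the orders of primitive groups with restricted nonabelian composition factors. *J. Algebra* 79, 1982.
4. L. Babai, D. Yu. Grigoryev and D. M. Mount. Isomorphism of graphs with bounded eigenvalue multiplicity. *STOC*, 1982.
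5. R. Belmonte, Y. Otachi and P. Schweitzer. Induced minor free graphs: isomorphism and clique-width. *Algorithmica* 80, 2018.
6. M. Bonamy, N. Bousquet, K. K. Dabrowski, M. Johnson, D. Paulusma and T. Pierron. Graph Isomorphism for $(H_1,H_2)$-free graphs: an almost complete dichotomy. arXiv:1811.12252.
7. H. Breu and D. G. Kirkpatrick. Unit disk graph recognition is NP-hard. *Comput. Geom.* 9, 1998.
8. G. Chen and I. Ponomarenko. *Coherent Configurations.* Central China Normal University Press, 2019.
9. W. Eberly. Decompositions of algebras over $\mathbb R$ and $\mathbb C$. *Comput. Complexity* 1, 1991.
10. S. Evdokimov and I. Ponomarenko. Isomorphism of coloured graphs with slowly increasing multiplicity of Jordan blocks. *Combinatorica* 19, 1999.
11. M. Grohe and D. Marx. Structure theorem and isomorphism test for graphs with excluded topological subgraphs. *SIAM J. Comput.* 44, 2015.
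12. M. Grohe and D. Neuen. Canonisation and definability for graphs of bounded rank width. *LICS*, 2019.
13. M. Grohe, D. Neuen and D. Wiebking. Isomorphism testing for graphs excluding small minors. *SIAM J. Comput.* 52, 2023.
14. M. Grohe and P. Schweitzer. Isomorphism testing for graphs of bounded rank width. *FOCS*, 2015.
15. M. Hajiaghayi and M. JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.
16. D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. *J. Combin. Theory Ser. A* 69, 1995.
17. S. Kratsch and P. Schweitzer. Graph isomorphism for graph classes characterized by two forbidden induced subgraphs. *Discrete Appl. Math.* 216, 2017.
18. G. S. Lueker and K. S. Booth. A linear time algorithm for deciding interval graph isomorphism. *J. ACM* 26, 1979.
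19. E. M. Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. *J. Comput. Syst. Sci.* 25, 1982.
20. E. M. Luks. Permutation groups and polynomial-time computation. In *Groups and Computation*, DIMACS Series 11, 1993.
21. G. L. Miller. Isomorphism of graphs which are pairwise $k$-separable. *Information and Control* 56, 1983.
22. M. Naszódi and S. Taschuk. On the transversal number and VC-dimension of families of positive homothets of a convex body. *Discrete Math.* 310, 2010.
23. D. Neuen. Graph isomorphism for unit square graphs. *ESA*, 2016.
24. D. Neuen. FPT isomorphism test for $F$-free tournaments. arXiv:2609.24804, 2026.
25. I. N. Ponomarenko. The isomorphism problem for classes of graphs closed under contraction. *J. Soviet Math.* 55, 1991.
26. P. Schweitzer. Towards an isomorphism dichotomy for hereditary graph classes. *Theory Comput. Syst.* 61, 2017.
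27. P. Schweitzer and D. Wiebking. A unifying method for the design of algorithms canonizing combinatorial objects. *STOC*, 2019.
28. Á. Seress. *Permutation Group Algorithms.* Cambridge University Press, 2003.
29. F. W. Sinden. Topology of thin film RC circuits. *Bell System Tech. J.* 45, 1966.
30. R. Uehara. Simple geometrical intersection graphs. *WALCOM*, 2008.
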